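\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Wo}{\mathring{W}^1_p}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Quasiconvexity does not guarantee existence of minimizers
in higher-dimensional nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

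\begin{abstract}
We ask whether Morrey's quasiconvexity can replace polyconvexity in the
existence theory for the elastic energy
$$
I(\varphi)=\int_\Omega W(D\varphi)\,dz,\qquad \Omega\subset\R^n .
$$
For $n\ge 9$ the answer is no, even under standard two-sided growth
conditions. Given $p>n$, we construct a smooth, frame-indifferent, strongly
quasiconvex function $W$, comparable to $|F|^p+(\det F)^{-1}$, for which $I$
is not weakly lower semicontinuous. A displacement problem with a convex body
force potential then has no minimizer, although all its deformations of finite
energy are continuous and injective almost everywhere. Among homeomorphisms
the same problem has a unique solution. Dimensions $n\le 8$ are not covered.\\
{\bf Keywords:} quasiconvexity, nonlinear elasticity, lower semicontinuity,
Sobolev homeomorphism, gradient Young measure.
\end{abstract}

\section{Introduction}

Equilibria of a hyperelastic body $\Omega\subset\R^n$ are sought as minimizers of
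\begin{equation}\label{eq:energy}
I(\varphi)+\int_\Omega\Theta(z,\varphi)\,dz,
\qquad I(\varphi)=\int_\Omega W(D\varphi)\,dz,
\end{equation}
where $W$ is the stored-energy function and $\Theta$ is the potential of the
body forces. Morrey \cite{Mor} identified quasiconvexity of $W$ as the
condition behind weak lower semicontinuity of $I$. His theory needs an upper
bound such as $W(F)\le C(1+|F|^p)$. That bound is incompatible with the basic
requirement of elasticity,
\begin{equation}\label{eq:barrier}
W(F)\to\infty\quad\text{as }\det F\to 0_+ .
\end{equation}

Ball \cite{Ball77} accommodated \eqref{eq:barrier} by assuming the stronger
condition of polyconvexity. He worked in the class
\begin{equation}\label{eq:AB}
\A_B=\{\varphi\in W^1_1(\Omega):\ I(\varphi)<\infty,\
\varphi|_{\partial\Omega}=\overline\varphi|_{\partial\Omega},\
J(z,\varphi)>0\text{ a.e.}\},
\end{equation}
where $J(z,\varphi)=\det D\varphi(z)$. If $W$ controls $|F|^p$ with $p>n$ and
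$\overline\varphi$ is a homeomorphism, the members of $\A_B$ are continuous
and injective almost everywhere \cite{Ball81}. Molchanova and Vodop$'$yanov
\cite{MV} added a bound $|D\varphi|^n/J\le M\in L_t(\Omega)$, $t>n-1$, to the
definition of the class and obtained minimizers that are homeomorphisms. Their
theorem, like Ball's, assumes polyconvexity and holds in every dimension.

Whether quasiconvexity is enough in the presence of \eqref{eq:barrier} is
Problem~1 in Ball's list \cite{Ball02}, where it is posed for $n=3$. For $p<n$
it is not enough, because cavities can open \cite{BM}; see also \cite{KRW}.
The question therefore concerns growth that rules out cavitation. In the plane,
Bene\v{s}ov\'a and Kru\v{z}\'ik \cite{BK} treated bi-Lipschitz sequences and
Bene\v{s}ov\'a and Kampschulte \cite{BKa} quasiconformal ones. Astala, Faraco,
Guerra, Koski and Kristensen \cite{AFGKK} proved planar lower semicontinuity
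theorems under a strengthened form of quasiconvexity. In any dimension, Conti
and Dolzmann \cite{CD} considered $W$ comparable to $|F|^p+\theta(\det F)$.
They showed that the quasiconvex envelope bounds the relaxed energy from above,
and that it gives the relaxed energy if it is polyconvex and $p\ge n$.

We show that in high dimensions quasiconvexity is not enough, in exactly this
growth class. Put
\begin{equation}\label{eq:Phi}
\Phi(F)=|F|^p+(\det F)^{-s}.
\end{equation}

\begin{theorem}\label{thm:intro}
Let $n\ge9$, $p>n$ and $1\le s<p/(p-1)$. There is a smooth, frame-indifferent,
quasiconvex stored-energy function $W$ with $c\,\Phi\le W\le C\,\Phi$, $c>0$,
that has the following property. For every bounded Lipschitz domain $\Omega$
and $\overline\varphi=\id$, the functional $I$ is not sequentially weakly lower
semicontinuous on $\A_B\subset W^1_p(\Omega)$, and the energy
\eqref{eq:energy} with $\Theta(z,\varphi)=|\varphi-z|^2$ has no minimizer
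in $\A_B$.
\end{theorem}

Our $W$ also satisfies the quasiconvexity inequality for all Sobolev
homeomorphisms. Passing from $\A_B$ to a class of homeomorphisms, as in
\cite{MV}, thus restores existence for this problem. We also find a gradient
Young measure that is generated by continuous, orientation-preserving, almost
everywhere injective mappings, but not by homeomorphisms.

The theorem does not settle the physical case $n=3$. It does show that a
positive answer there, with Morrey's definition and the class $\A_B$, would
have to depend on the dimension.

The proof starts from Bing's monotone mapping of $\R^3$, which sends two linked
circles to two different points \cite{Bing}. Kangasniemi and Onninen \cite{KO}
gave a Sobolev version of this mapping and used push-forwards of differential
forms to restrict the homology of fibers. We use both ideas. Collapsing a
surface at finite elastic energy by a power law is the mechanism of the
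Lavrentiev gap of Almi, Kr\"omer and Molchanova \cite{AKM}; other gaps in
elasticity appear in \cite{FHM,BHMR}. Those gaps concern polyconvex energies
and special boundary data. A failure of lower semicontinuity needs more: the
topological defect must be detectable from the distribution of the gradient
alone, with no information on position or scale.

To achieve this we repeat Bing's mapping periodically and add six components
whose gradient records the position in the period cell. We prove that every
sequence with the same gradient distribution reproduces the whole pattern at
some place and scale. The extra components are resonant plane waves, in the
tradition of the examples of \v{S}ver\'ak \cite{Sv} and Grabovsky \cite{Gr}.
The energy is then obtained as an envelope, using the averaging over
translations from \cite{CD}.

Section~2 fixes the notion of quasiconvexity, and Section~3 collects the tools.
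Section~4 contains the full statement and its proof. Section~5 gives two
examples.

\section{The concept of quasiconvexity}

Let $\M^n_+$ be the set of $n\times n$ matrices with positive determinant, and
let $|F|$ be the Euclidean norm. Functions on $\M^n_+$ are extended by
$+\infty$ to all other matrices. We write $\Wo(\Omega)$ for the closure of
$C_0^\infty(\Omega;\R^n)$ in $W^1_p$. For $p>n$ we always take continuous
representatives.

\begin{definition}
A function $W:\M^n_+\to[0,\infty)$ is \emph{quasiconvex} if
\begin{equation}\label{eq:qc}
\int_\Omega W(D\varphi)\,dz\ge|\Omega|\,W(A)
\end{equation}
for every bounded Lipschitz domain $\Omega$, every matrix $A$ and every
Lipschitz mapping $\varphi$ with $\varphi(z)=Az$ on $\partial\Omega$. It is
\emph{frame-indifferent} if $W(RF)=W(F)$ for all $R\in SO(n)$.
\end{definition}

This includes the version with test functions in $C_0^\infty$. The mean of
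$J(z,\varphi)$ is $\det A$, so both sides of \eqref{eq:qc} are infinite when
$\det A\le0$.

If \eqref{eq:qc} holds for all $\varphi\in Az+\Wo(\Omega)$, then $W$ is called
\emph{$W^1_p$-quasiconvex}. This is necessary for weak lower semicontinuity in
$W^1_p$ \cite{BM}. For finite integrands with $0\le W\le C(1+|F|^p)$ the two
notions agree by density. For $p>n$, Jensen's inequality shows that $\Phi$ is
$W^1_p$-quasiconvex. We also use that
\begin{equation}\label{eq:submult}
\Phi(FG)\le\Phi(F)\,\Phi(G),\qquad 1+|F|^2\le C\,\Phi(F).
\end{equation}

\section{Preliminaries}

In this section $p>n\ge 2$ and $\Omega$ is a bounded Lipschitz domain.
Mappings in $\id+\Wo(\Omega)$ are extended to $\R^n$ by the identity.

\begin{theorem}[\cite{Ball81}]\label{thm:ball}
Let $\varphi\in\id+\Wo(\Omega)$ and $J(z,\varphi)>0$ a.e. Then
$\varphi(\overline\Omega)=\overline\Omega$, almost every point has exactly one
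preimage, and $\int f(\varphi(z))J(z,\varphi)\,dz=\int f(y)\,dy$ for
measurable $f\ge0$.
\end{theorem}

\begin{theorem}[see \cite{Ball77,Mul}]\label{thm:minors}
If $v_j\rightharpoonup v$ in $W^1_{p,\loc}$, then each minor of $Dv_j$
converges weakly in $L_{1,\loc}$ to the same minor of $Dv$.
\end{theorem}

\begin{theorem}[Reshetnyak \cite{Resh}; see \cite{Mul}]\label{thm:resh}
If $v_j\rightharpoonup v$ in $W^1_{p,\loc}$ on a connected open set and
$\dist(Dv_j,SO(n))\to0$ locally in measure, then $v$ is a rigid motion.
\end{theorem}

\begin{theorem}[Disc theorem \cite{Pal}]\label{thm:disc}
A smooth embedding of a closed round ball of $S^3$ into $S^3$ extends to a
diffeomorphism of $S^3$.
\end{theorem}

Below $H^1$ is de Rham cohomology. By Poincar\'e duality, a closed $1$-form
$\omega$ on an open subset of $\R^n$ is exact if $\int\omega\wedge\eta=0$ for
all closed $(n-1)$-forms $\eta$ with compact support in that set.

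\begin{definition}
A proper continuous mapping $\varphi:\R^n\to\R^n$ is \emph{acyclic} if
$H^1(\varphi^{-1}(V))=0$ for every open set $V$ with $H^1(V)=0$.
\end{definition}

Only degree one is involved in this definition. Homeomorphisms are acyclic, and
so are compositions of acyclic mappings. The next lemma uses the method of
\cite{KO}.

\begin{lemma}\label{lem:acyclic}
Let $\varphi\in\id+\Wo(\Omega)$ and $J=J(\cdot,\varphi)>0$ a.e. Suppose that
$\varphi$ is injective on $\overline\Omega$, or that $\varphi$ is Lipschitz and
$1/J\in L_1(\Omega)$. Then $\varphi$ is acyclic.
\end{lemma}

\begin{proof}
In the first case $\varphi$ is a homeomorphism of $\R^n$, by
Theorem~\ref{thm:ball}.

In the second case let $H^1(V)=0$ and $U=\varphi^{-1}(V)$. Take smooth closed
forms $\omega$ and $\eta$ on $U$, of degrees $1$ and $n-1$, with $\eta$
compactly supported. By Theorem~\ref{thm:ball} there are measurable forms
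$\widetilde\omega$, $\widetilde\eta$ on $V$ with
$\varphi^*\widetilde\omega=\omega$ and $\varphi^*\widetilde\eta=\eta$ a.e.
Since $D\varphi$ is bounded,
$$
|\widetilde\omega|\circ\varphi\le C|\omega|/J,\qquad
|\widetilde\eta|\circ\varphi\le C|\eta|/J .
$$
Changing variables and using $1/J\in L_{1,\loc}$, we see that
$\widetilde\omega\in L_{2,\loc}(V)$, and that $\widetilde\eta\in L_2(V)$ has
compact support.

For a test $(n-2)$-form $\vartheta$ on $V$, the form $\varphi^*\vartheta$ has
compact support in $U$. Hence
$$
\int_V\widetilde\omega\wedge d\vartheta
=\int_U\omega\wedge d(\varphi^*\vartheta)=0 .
$$
Thus $\widetilde\omega$ is closed, and $\widetilde\omega=dh$ with
$h\in W^1_{2,\loc}(V)$. For every smooth function $g$,
$$
\int_V dg\wedge\widetilde\eta=\int_U d(g\circ\varphi)\wedge\eta=0 .
$$
By approximation this holds for $g=h$. Therefore
$\int_U\omega\wedge\eta=\int_V\widetilde\omega\wedge\widetilde\eta=0$, and
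$\omega$ is exact.
\end{proof}

\section{The Main Result}

\subsection{Non-existence theorem}

From now on $n\ge9$, $p>n$, $1\le s<p/(p-1)$, and $Q=(0,1)^n$.

\begin{theorem}\label{thm:main}
There are $W\in C^\infty(\M^n_+)$ and constants $c,C>0$ such that:
\begin{itemize}
\item[{\bf (a)}] $W$ is frame-indifferent and $c\,\Phi\le W\le C\,\Phi$;
\item[{\bf (b)}] if $\Omega$ is a bounded Lipschitz domain, $A\in\M^n_+$, and
$\varphi\in Az+\Wo(\Omega)$ is Lipschitz or is injective on $\overline\Omega$,
then
$$
\int_\Omega W(D\varphi)\,dz\ge|\Omega|\,W(A)+c\int_\Omega|D\varphi-A|^2\,dz;
$$
\item[{\bf (c)}] there is $\phi\in\id+\Wo(Q)$ with
$\int_QW(D\phi)\,dz<W(\Id)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:young}
There is a sequence $\phi_k\in\id+\Wo(Q)$ with
$\sup_k\int_Q\Phi(D\phi_k)\,dz<\infty$ whose gradients generate a homogeneous
Young measure $\nu$ with the following property. No sequence of injective
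mappings that is bounded in $W^1_p$ on some bounded domain generates $\nu$.
\end{theorem}

\subsection{Proof of the non-existence theorem}

The proof has three parts. We first build a periodic deformation $\varphi_*$
(subsections \ref{ss:bing} and \ref{ss:pattern}). We then show that acyclic
mappings cannot imitate its gradient (subsections \ref{ss:rigid} and
\ref{ss:obstruction}). Finally we turn this fact into a stored-energy function
(subsections \ref{ss:envelope}--\ref{ss:nonattain}).

\subsubsection{A mapping that separates two linked circles.}\label{ss:bing}

\begin{lemma}\label{lem:bing}
There is a continuous mapping $u_0\in W^1_{p,\loc}(\R^3;\R^3)$, equal to the
identity outside the unit ball $B$, with the following properties.
\begin{enumerate}
\item $J(\cdot,u_0)>0$ a.e.\ and $J(\cdot,u_0)^{-s}\in L_1(B)$. The derivative
$Du_0$ is continuous outside a closed null set.
\item For some compact null set $\Sigma\subset B$, the mapping $u_0$ is a
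locally bi-Lipschitz homeomorphism of $\R^3\setminus\Sigma$ onto the complement
of a segment.
\item There are smooth closed curves $\gamma_\pm\subset B$ and points
$a_+\ne a_-$ with $u_0(\gamma_\pm)=\{a_\pm\}$. On $\R^3\setminus\gamma_-$
there is a smooth closed $1$-form $\omega_0$ with
$\int_{\gamma_+}\omega_0\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$
d(x)=\max\{|x_2|-x_1,\ |x_3|+x_1\}-1 .
$$
Then $T=\{d\le0\}=\{|x_2|\le1+x_1,\ |x_3|\le1-x_1\}$ is a tetrahedron. We close
up its exterior in two ways, by collapsing $\partial T$ and by gluing the faces
in pairs.

\emph{Collapsing.} Choose $\beta$ with $1-1/p<\beta<1/s$. On $\{d\ge0\}$ put
$$
\kappa(x)=(x_1,\lambda x_2,\lambda x_3),\qquad \lambda=\min\{1,d(x)\}^\beta .
$$
Then $\kappa=\id$ on $\{d\ge1\}$, and $\kappa(x)=x_1e_1$ on $\partial T$. The
function $d$ is nondecreasing along each ray that leaves the $x_1$-axis at a
right angle. Hence $\kappa$ maps $\{d>0\}$ homeomorphically onto the complement
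of the segment $[-e_1,e_1]$.

Consider the part of $\{0<d<1\}$ where $d=|x_2|-x_1-1$; the other part is
symmetric. There
$$
|D\kappa|\le Cd^{\beta-1},\qquad
J(x,\kappa)=d^{2\beta-1}(d+\beta|x_2|).
$$
In particular $\kappa$ is locally bi-Lipschitz on $\{d>0\}$. Use $(d,x_2,x_3)$
as coordinates; this change has Jacobian of modulus one. Since $p(1-\beta)<1$,
the function $|D\kappa|^p$ is integrable. Integrating first in $x_2$, we bound
the integral of $J(x,\kappa)^{-s}$ by
$$
C\int_0^1t^{-s(2\beta-1)}\,t^{1-s}\log\frac2t\,dt
=C\int_0^1t^{1-2\beta s}\log\frac2t\,dt<\infty .
$$

\emph{Gluing.} Define $\Psi:T\to S^3\subset\C^2$ by $\Psi=h/|h|$, where
$$
h_1=(1+x_1)\,e^{i\pi x_2/(1+x_1)},\qquad
h_2=(1-x_1)\,e^{i\pi x_3/(1-x_1)},
$$
and $h_1=0$ if $x_1=-1$, $h_2=0$ if $x_1=1$. This mapping is continuous. It
sends $\partial T$ onto the union $\Sigma_0$ of the two discs
$\{h_1\in(-\infty,0]\}$ and $\{h_2\in(-\infty,0]\}$ in $S^3$. It sends the
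interior of $T$ diffeomorphically onto $S^3\setminus\Sigma_0$. We have
$$
|h_1|\,d\arg h_1=\pi\Bigl(dx_2-\frac{x_2}{1+x_1}\,dx_1\Bigr),\quad
|h_2|\,d\arg h_2=\pi\Bigl(dx_3+\frac{x_3}{1-x_1}\,dx_1\Bigr),
$$
so $D\Psi$ and its inverse are bounded. Also
$x_1=(|h_1|-|h_2|)/(|h_1|+|h_2|)$, so $\Psi(x)$ determines $x_1$.

Let $\iota:\{d\ge0\}\cup\{\infty\}\to T$ be the homeomorphism that preserves
rays from the origin, fixes $\partial T$, equals $x/|x|^2$ for $|x|\ge10$, and
is affine on each ray in between. It is piecewise smooth and bi-Lipschitz in
the spherical metric. Near $\infty$ the mapping $\Psi\circ\iota$ is a smooth
embedding. By Theorem~\ref{thm:disc} there is a diffeomorphism
$H:S^3\to\R^3\cup\{\infty\}$ such that $\Pi=H\circ\Psi\circ\iota$ is the
identity near $\infty$. Put $\Sigma=H(\Sigma_0)=\Pi(\partial T)$. Then $\Pi$
maps $\{d>0\}$ homeomorphically onto $\R^3\setminus\Sigma$, and $D\Pi$ and its
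inverse are bounded. It preserves orientation, since $\{d>0\}$ is connected.

\emph{The mapping.} The mapping $\kappa$ is constant on the fibers of $\Pi$,
because on $\partial T$ it depends only on $x_1$. So $\kappa=u_0\circ\Pi$ for
a continuous $u_0$. Almost every line in a given direction meets $\Sigma$ in a
finite set, and $Du_0\in L_{p,\loc}$ by the estimates above. Hence
$u_0\in W^1_{p,\loc}$, and properties 1 and 2 follow from those of $\kappa$
and $\Pi$.

The circles $\gamma_+=H(\{h_2=0\})$ and $\gamma_-=H(\{h_1=0\})$ correspond to
$x_1=\pm1$ and are sent to $\pm e_1$. Take $\omega_0=(H^{-1})^*\,d\arg h_1$.
Finally, conjugate by a dilation so that $\Sigma\subset B$ and $u_0=\id$
outside $B$.
\end{proof}

\subsubsection{The periodic pattern.}\label{ss:pattern}

Let $m=n-3$. Write $z=(x,\xi)\in\R^3\times\R^m$, and identify $\R^m$ with
$\C^3\times\R^{m-6}$. This is the only reason for assuming $n\ge9$.

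Let $u_*(x)=q+u_0(x-q)$, where $q$ is a point of $2\pi\Z^3$ nearest to $x$.
Define $w_*:\R^3\to\C^3\subset\R^m$ by
$$
w_{*,l}(x)=-i\,e^{ix_l}+\tfrac i4\,e^{-i(x_1+x_2+x_3)},\qquad l=1,2,3 .
$$
The pattern is
\begin{equation}\label{eq:pattern}
\varphi_*(x,\xi)=\bigl(u_*(x),\ \xi+w_*(x)\bigr).
\end{equation}
The difference $\varphi_*-\id$ is periodic in $x$ and independent of $\xi$.

For $\zeta\in\C^4$ let $N(\zeta)$ be the complex $3\times3$ matrix with entries
$\zeta_l\delta_{lk}+\zeta_4/4$. The linear mapping $N$ is injective, and
$$
Dw_*(x)=N(\zeta_*(x)),\qquad
\zeta_*(x)=\bigl(e^{ix_1},e^{ix_2},e^{ix_3},e^{-i(x_1+x_2+x_3)}\bigr).
$$
The mapping $\zeta_*$ is a homeomorphism of $\R^3/2\pi\Z^3$ onto the torus
$$
\T=\{\zeta\in\C^4:\ |\zeta_1|=\dots=|\zeta_4|=1,\
\zeta_1\zeta_2\zeta_3\zeta_4=1\}.
$$
So $Dw_*(x)$ determines $x$ modulo the lattice.

Let $K$ be the set of all matrices
$$
\begin{pmatrix}R\,Du_*(x)&0\\ Dw_*(x)&\Id_m\end{pmatrix},
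$$
where $R\in SO(3)$ and $x$ runs over the open set of full measure on which
$u_*$ is of class $C^1$. Let $Y$ be the $n\times m$ matrix formed by the last
$m$ columns of $\Id$. Then $FY=Y$ for $F\in K$, and $|Y|^2=m$.

\begin{lemma}\label{lem:test}
There are $\phi_k\in\id+\Wo(Q)$ such that
$$
E:=\sup_k\int_Q\Phi(D\phi_k)\,dz<\infty,\qquad
|\{z\in Q:\ D\phi_k\notin K\}|\to0 .
$$
Their gradients generate the homogeneous Young measure $\nu$ given by the
distribution of $D\varphi_*$ over a period cell.
\end{lemma}

\begin{proof}
For odd $k$ let $Q_k=(-k\pi,k\pi)^n$. We switch off $u_*$ near the boundary by
shrinking its support. Let $\tau(\xi)$ be the minimum of $1$ and the distance
from $\xi$ to the boundary of $(-k\pi,k\pi)^m$. With $q$ as above, put
$$
S_1(x,\xi)=\Bigl(q+\tau(\xi)\,u_0\Bigl(\frac{x-q}{\tau(\xi)}\Bigr),\ \xi\Bigr).
$$
This mapping extends continuously by the identity to $\partial Q_k$. Its
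Jacobian is that of $u_0$ at $(x-q)/\tau$, and $|DS_1|\le C(1+|Du_0|)$ with the
same argument. Since $\tau\le1$, we get $\int_{Q_k}\Phi(DS_1)\le Ck^n$.

Choose $\chi\in C_0^\infty(Q_k)$ with $0\le\chi\le1$ and
$|\nabla\chi|\sup|w_*|\le1/2$, equal to $1$ outside a boundary layer of width
independent of $k$. Then $S_2(x,\xi)=(x,\xi+\chi(x,\xi)w_*(x))$ is a
diffeomorphism of $Q_k$, with bi-Lipschitz constant independent of $k$.

Therefore $\int_{Q_k}\Phi(D(S_1\circ S_2))\le Ck^n$. Moreover
$S_1\circ S_2=\varphi_*$ outside a boundary layer of bounded width. Rescaling
$Q_k$ to $Q$ gives $\phi_k$.
\end{proof}

\subsubsection{Rigidity of the pattern.}\label{ss:rigid}

The first lemma says that a weak limit either keeps the waves intact or loses
them completely.

\begin{lemma}\label{lem:dichotomy}
Let $\psi_j\rightharpoonup\psi$ in $W^1_{p,\loc}(\R^n)$, and let
$\dist(D\psi_j,K)\to0$ locally in measure. Denote by $w_j$ and $w$ the
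$\C^3$-components of $\psi_j$ and $\psi$. Then either $D_xw=0$, or
$$
D_xw=Dw_*(\mu x+x_0)\quad\text{for some }\mu\in\R,\ x_0\in\R^3 .
$$
In the second case $D_xw_j\to D_xw$ in $L_{2,\loc}$.
\end{lemma}

\begin{proof}
Since $p>3$, the distances tend to zero in $L_{3,\loc}$. Hence $D_\xi\psi=Y$,
so $D_xw$ does not depend on $\xi$. There are also measurable functions
$\zeta^j$ with values in $\T$ such that $D_xw_j-N(\zeta^j)\to0$ in
$L_{3,\loc}$. They converge weakly-$*$ to a function $\zeta=\zeta(x)$ with
$D_xw=N(\zeta)$. Complex minors of $D_xw_j$ are linear combinations of minors
of $D\psi_j$. By Theorem~\ref{thm:minors}, the minors of $N(\zeta^j)$ therefore
converge weakly to those of $N(\zeta)$.

The $2\times2$ minors of $N(\zeta)$ include $\frac14\zeta_l\zeta_4$ and
$\zeta_k\zeta_l+\frac14\zeta_4(\zeta_k+\zeta_l)$ for distinct $k,l\le3$. So
each product of two different coordinates of $\zeta$ is a linear combination of
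minors. Further,
$$
\det N(\zeta)=\zeta_1\zeta_2\zeta_3+
\tfrac14\zeta_4(\zeta_1\zeta_2+\zeta_1\zeta_3+\zeta_2\zeta_3).
$$
On $\T$ we have the identities
\begin{gather}
\zeta_1\zeta_2=\overline{\zeta_3\zeta_4},\qquad
\zeta_1\zeta_3=\overline{\zeta_2\zeta_4},\qquad
\zeta_1\zeta_4=\overline{\zeta_2\zeta_3},\label{eq:quadratic}\\
\det N(\zeta)=\ell(\zeta):=\overline{\zeta_4}+
\tfrac14\bigl(\overline{\zeta_1}+\overline{\zeta_2}+\overline{\zeta_3}\bigr).
\label{eq:cubic}
\end{gather}
They are real-linear relations between minors, so the limit $\zeta(x)$
satisfies them almost everywhere.

We solve these equations in $\C^4$. If one coordinate vanishes, then by
\eqref{eq:quadratic} all six products vanish, and at most one coordinate is
nonzero. Then $\det N(\zeta)=0$, and \eqref{eq:cubic} gives $\zeta=0$. If no
coordinate vanishes, \eqref{eq:quadratic} shows that all have the same modulus
$r>0$. It also gives $\zeta_1\zeta_2\zeta_3=r^2\overline{\zeta_4}$ and the
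three similar identities, so $\det N(\zeta)=r^2\ell(\zeta)$. Since
$|\ell(\zeta)|\ge r/4$, we get $r=1$ and $\zeta\in\T$. Thus
$\zeta(x)\in\T\cup\{0\}$ almost everywhere.

Next we use that the rows of $N(\zeta)$ are gradients. Comparing the two
off-diagonal entries of each row gives
$\partial_1\zeta_4=\partial_2\zeta_4=\partial_3\zeta_4$. Comparing them with
the diagonal entry then gives $\partial_k\zeta_l=0$ for distinct $k,l\le3$. So
$\zeta_l=\zeta_l(x_l)$ for $l\le3$, and $\zeta_4=\zeta_4(x_1+x_2+x_3)$. Since
$|\zeta_1(x_1)|=|\zeta_2(x_2)|$ a.e., this modulus is constant. Hence either
$\zeta=0$ a.e., or $\zeta\in\T$ a.e.

In the second case
$$
\zeta_1(x_1)\,\zeta_2(x_2)\,\zeta_3(x_3)=\overline{\zeta_4(x_1+x_2+x_3)} .
$$
Integrate against a test function of $(x_2,x_3)$ that does not annihilate
$\zeta_2\zeta_3$. This shows that $\zeta_1$ is smooth, and the same follows for
the other coordinates. Logarithmic differentiation gives
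$$
\zeta_1'/\zeta_1=\zeta_2'/\zeta_2=\zeta_3'/\zeta_3=-\zeta_4'/\zeta_4 .
$$
The common value is a constant $i\mu$ with $\mu$ real, so
$\zeta(x)=\zeta_*(\mu x+x_0)$. Finally, $|\zeta^j|=|\zeta|$, so weak
convergence implies strong convergence in $L_{2,\loc}$.
\end{proof}

We now choose a scale at which the waves are neither constant nor lost.

\begin{lemma}\label{lem:rigid}
Let $\varphi_j\rightharpoonup\id$ in $W^1_p(\Omega)$ for a bounded domain
$\Omega$, and let $\dist(D\varphi_j,K)\to0$ in measure. Then, along a
subsequence, there are similarities $L_j$, $L_j'$ of $\R^n$ such that the
domains of $L'_j\circ\varphi_j\circ L_j$ exhaust $\R^n$ and
$$
L'_j\circ\varphi_j\circ L_j\to\varphi_*\quad\text{locally uniformly.}
$$
\end{lemma}

\begin{proof}
\emph{Choice of the point.} Put $e_j=\min\{1,\dist(D\varphi_j,K)\}$. Extend
$e_j$ and $|D\varphi_j|^p$ by zero, and fix a ball $B_0\Subset\Omega$. Let
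$\mathcal M$ be the Hardy--Littlewood maximal operator. Since $e_j\to0$ in
$L_1$, the weak type $(1,1)$ inequality provides Lebesgue points $z_j\in B_0$
of $D\varphi_j$ with
\begin{equation}\label{eq:maximal}
\mathcal M(|D\varphi_j|^p)(z_j)\le C,\qquad \mathcal M e_j(z_j)\to0 .
\end{equation}
In particular $e_j(z_j)\to0$.

\emph{Choice of the scale.} Let $g_j$ be four times the $x_2$-derivative of the
first $\C$-component of $\varphi_j$. On $K$ this entry equals $\zeta_4$ and has
modulus one, so $|g_j(z_j)|\to1$. On the other hand $g_j\rightharpoonup0$, so
for each fixed small $r$ the mean of $g_j$ over $B(z_j,r)$ tends to zero. The
mean is continuous in $r$. Hence there are $r_j\to0$ such that the mean of
$g_j$ over $B(z_j,r_j)$ has modulus exactly $1/2$.

Put $\psi_j(z)=r_j^{-1}(\varphi_j(z_j+r_jz)-\varphi_j(z_j))$. By
\eqref{eq:maximal}, a subsequence converges weakly in $W^1_{p,\loc}(\R^n)$, and
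hence locally uniformly, to some $\psi$. Also $\dist(D\psi_j,K)\to0$ locally in
measure. Apply Lemma~\ref{lem:dichotomy}. The mean of the limit $\zeta_4$ over
the unit ball has modulus $1/2$. This excludes both $D_xw=0$ and $\mu=0$.
Replacing $\psi_j(z)$ by $\mu\,\psi_j\bigl((z-(x_0,0))/\mu\bigr)$, we may
assume that $\mu=1$ and $x_0=0$.

\emph{Identification of the limit.} Along a further subsequence,
$D_xw_j\to Dw_*$ and $\dist(D\psi_j,K)\to0$ almost everywhere. Take a point
$z=(x,\xi)$ where this holds and near which $\varphi_*$ is $C^1$. Choose
matrices in $K$, with parameters $R_j$ and $x^j$, whose distance from
$D\psi_j(z)$ tends to zero. Then $Dw_*(x^j)\to Dw_*(x)$. Hence $x^j\to x$
modulo the lattice, and $Du_*(x^j)\to Du_*(x)$. This proves that
$$
\dist\bigl(D\psi_j\,(D\varphi_*)^{-1},SO(n)\bigr)\to0\quad\text{a.e.}
$$

On the dense open set $O=(\R^3\setminus(\Sigma+2\pi\Z^3))\times\R^m$ the
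mapping $\varphi_*$ is a locally bi-Lipschitz homeomorphism. Its image is the
product of $\R^m$ with the complement of a periodic family of disjoint
segments, and so is connected. Theorem~\ref{thm:resh}, applied to
$\psi_j\circ\varphi_*^{-1}$ on this image, gives a rigid motion $L$ with
$\psi=L\circ\varphi_*$ on $O$. By continuity this holds everywhere. Thus
$L^{-1}\circ\psi_j\to\varphi_*$ locally uniformly.
\end{proof}

\subsubsection{The topological obstruction.}\label{ss:obstruction}

\begin{lemma}\label{lem:obstruction}
A sequence as in Lemma~\ref{lem:rigid} cannot consist of injective mappings.
Nor can it consist of restrictions of acyclic mappings.
\end{lemma}

\begin{proof}
The mapping $\varphi_*$ sends the closed curve
$\Gamma_+=\{(x,-w_*(x)):x\in\gamma_+\}$ to the point $b=(a_+,0)$. It sends
$\Gamma_-=\gamma_-\times\R^m$ into $\{a_-\}\times\R^m$. Put
$\delta=|a_+-a_-|/3$ and $V=B(b,2\delta)$. Since $\varphi_*-\id$ is bounded,
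there is a ball $B'\supset\Gamma_+$ with $|\varphi_*-b|\ge3\delta$ on
$\partial B'$.

By Lemma~\ref{lem:rigid}, some $\psi=L_j'\circ\varphi_j\circ L_j$ satisfies
$|\psi-\varphi_*|<\delta$ on $\overline{B'}$. The open set
$U=B'\cap\psi^{-1}(V)$ contains $\Gamma_+$ and misses $\Gamma_-$. So the
pull-back of $\omega_0$ under $(x,\xi)\mapsto x$ is closed and not exact on
$U$. Hence $H^1(U)\ne0$.

Since $\psi(\partial B')$ misses $V$, the set $U$ is open and closed in
$\psi^{-1}(V)$, and $\psi:U\to V$ is proper. If $\psi$ is acyclic, it follows
that $H^1(U)=0$. If $\psi$ is injective, then $\psi(U)$ is nonempty, open and
closed in $V$, so $U$ is homeomorphic to the ball $V$. Both cases contradict
$H^1(U)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:young}]
Take $\phi_k$ and $\nu$ from Lemma~\ref{lem:test}. The measure $\nu$ is carried
by $K$ and has barycenter $\Id$. So any bounded sequence in $W^1_p$ that
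generates $\nu$ satisfies the hypotheses of Lemma~\ref{lem:rigid}, after
passing to a subsequence and subtracting a constant. Now apply
Lemma~\ref{lem:obstruction}.
\end{proof}

\subsubsection{The acyclic envelope.}\label{ss:envelope}

Let $\G$ be the set of acyclic $v\in\id+\Wo(Q)$ with $\int_Q\Phi(Dv)<\infty$.
Placing rescaled members of $\G$ in finitely many disjoint subcubes of $Q$
gives a member of $\G$, because the result is a composition of acyclic
mappings.

For a continuous function $f$ on $\M^n_+$ with $\Phi\le f\le C\Phi$, put
$$
f_v(F)=\int_Qf(F\,Dv)\,dz,\qquad \overline f(F)=\inf_{v\in\G}f_v(F).
$$
By \eqref{eq:submult} and dominated convergence, $f_v$ is continuous and
$f_v\le C_v\Phi$. So $\overline f$ is upper semicontinuous. Since $\Phi$ is
$W^1_p$-quasiconvex, $\Phi\le\overline f\le f$.

\begin{lemma}\label{lem:envelope}
Let $\Omega$ be a bounded Lipschitz domain, let $\varphi\in\id+\Wo(\Omega)$ be
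acyclic, and let $A\in\M^n_+$. Then
$\int_\Omega\overline f(A\,D\varphi)\,dz\ge|\Omega|\,\overline f(A)$.
\end{lemma}

\begin{proof}
We may assume that the integral is finite. After rescaling and extending by the
identity, we may assume that $\Omega=Q$ and $\varphi\in\G$. Put $g=A\,D\varphi$
and fix $\varepsilon>0$.

By the Lindel\"of property, $\overline f=\inf_kf_{v_k}$ for a sequence
$v_k\in\G$ with $v_1=\id$. By dominated convergence, for large $k_0$,
$$
\int_Q\min_{k\le k_0}f_{v_k}(g)\,dz<\int_Q\overline f(g)\,dz+\varepsilon .
$$
Approximate the sets on which the minimum is attained by unions of grid cubes.
This gives a partition of $Q$ into congruent cubes $Q_i$, and mappings
$v^i\in\{v_1,\dots,v_{k_0}\}$, such that
\begin{equation}\label{eq:partition}
\sum_i\int_{Q_i}f_{v^i}(g)\,dz<\int_Q\overline f(g)\,dz+2\varepsilon .
\end{equation}
With a fine enough grid we can take $v^i=\id$ whenever $Q_i$ touches
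$\partial Q$.

Divide each $Q_i$ into smaller cubes $q+\delta Q$. Define $v\in\G$ by
$v(q+\delta t)=q+\delta v^i(t)$ for $t\in Q$. Following \cite{CD}, we compose
with translates of $v$:
$$
\varphi_a(z)=\varphi\bigl(v(z-a)+a\bigr),\qquad a\in\delta Q .
$$
Each $\varphi_a$ is acyclic. It equals $\varphi$ outside $Q$ and on
$Q\setminus(Q+a)$.

For almost every $a$, the mapping $\varphi_a$ lies in $W^1_p$ and obeys the
chain rule. To see this, let $\varphi^l$ be mollifications of $\varphi$. They
converge uniformly, and by Fubini's theorem, for each bounded open set $Z$,
$$
\int_{\delta Q}\int_Z|D\varphi^l-D\varphi|^p(v(z)+a)\,|Dv(z)|^p\,dz\,da
\le\|D\varphi^l-D\varphi\|_{L_p(\R^n)}^p\int_Z|Dv|^p\,dz .
$$
The right side tends to zero. So along a subsequence we can pass to the limit
in the chain rule for $\varphi^l$, for almost every $a$.

Now substitute $z=a+q+\delta t$ and $y=a+q+\delta v^i(t)$. The points $a+q$
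fill $Q_i$ exactly once, so
$$
\frac1{\delta^n}\int_{\delta Q}\int_{Q+a}f(A\,D\varphi_a)\,dz\,da
=\sum_i\int_Q\int_{Q_i+\delta v^i(t)}f\bigl(g(y)Dv^i(t)\bigr)\,dy\,dt .
$$
The last integrand is at most $C\,\Phi(g(y))\,\Phi(Dv^i(t))$. Hence, as
$\delta\to0$, the right side tends to the left side of \eqref{eq:partition}.
The integral of $f(g)$ over $Q\setminus(Q+a)$ tends to zero uniformly in $a$.
So for some $\delta$ and $a$ we have $\varphi_a\in\G$ and
$$
\overline f(A)\le\int_Qf(A\,D\varphi_a)\,dz
<\int_Q\overline f(g)\,dz+3\varepsilon .\qedhere
$$
\end{proof}

\subsubsection{The stored-energy function.}\label{ss:energy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\Lambda>0$ put
$$
f^\Lambda=\Phi+\Lambda P,\qquad
P(F)=\min\{1,\dist(F,SO(n)K)\}+|FY|^2 .
$$
This function is continuous and frame-indifferent, and
$\Phi\le f^\Lambda\le C_\Lambda\Phi$. Its envelope $\overline{f^\Lambda}$ is
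frame-indifferent too. The term $|FY|^2$ penalizes stretching in the
$\xi$-directions. Together with the boundary condition, it will fix the
rotation of these directions.

Let $E$ be the constant of Lemma~\ref{lem:test}. We claim that for some
$\Lambda$ and some neighborhood $\mathcal U\Subset\M^n_+$ of $\Id$,
\begin{equation}\label{eq:claim}
\overline{f^\Lambda}\ge E+\Lambda m+2\quad\text{on }\mathcal U .
\end{equation}
Suppose not. Then for each integer $j$ there are $A_j\in\M^n_+$ with
$|A_j-\Id|\le1/j$ and $v_j\in\G$ such that the acyclic mapping
$\varphi_j=A_jv_j$ satisfies
$$
\int_Qf^j(D\varphi_j)\,dz<E+jm+2 .
$$
Replace $v_j$ by $j^n$ rescaled copies of itself. This keeps the inequality and
makes $\varphi_j\to\id$ uniformly on $Q$. The mean of $D\varphi_j$ is $A_j$, so
$$
\int_Q|D\varphi_jY|^2\,dz=|A_jY|^2+\int_Q|(D\varphi_j-A_j)Y|^2\,dz .
$$
Since $|A_jY|^2\ge m-C/j$, we obtain
$$
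\int_Q\Phi(D\varphi_j)\,dz+
j\int_Q\Bigl(\min\{1,\dist(D\varphi_j,SO(n)K)\}+|(D\varphi_j-A_j)Y|^2\Bigr)dz
\le C .
$$
Hence $\varphi_j\rightharpoonup\id$ in $W^1_p(Q)$, and both
$\dist(D\varphi_j,SO(n)K)$ and $|D\varphi_jY-Y|$ tend to zero in measure.

Suppose that $|F-RF'|\le\varepsilon$ and $|FY-Y|\le\varepsilon$, where
$R\in SO(n)$, $F'\in K$ and $\varepsilon\le1$. Since $F'Y=Y$, we have
$|RY-Y|\le2\varepsilon$. So $R$ is within $C\varepsilon$ of a matrix
$\diag(R',\Id_m)$ with $R'\in SO(3)$. Such matrices preserve $K$, and therefore
$\dist(F,K)\le C\varepsilon(1+|F|)$. It follows that $\dist(D\varphi_j,K)\to0$
in measure. This contradicts Lemma~\ref{lem:obstruction} and proves
\eqref{eq:claim}.

Fix this $\Lambda$ and write $f=f^\Lambda$. On $K$ we have $P=m$. By
Lemma~\ref{lem:test} and H\"older's inequality, $\int_QP(D\phi_k)\to m$. Take
$\phi=\phi_k$ with $k$ large. After shrinking $\mathcal U$, dominated
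convergence gives
\begin{equation}\label{eq:gain}
\int_Q\overline f(D\phi\,G)\,dz\le\int_Qf(D\phi\,G)\,dz<E+\Lambda m+1
\quad\text{for all }G\in\mathcal U .
\end{equation}
Choose $\rho\in C_0^\infty(\mathcal U)$ with $\rho\ge0$ and $\int\rho=1$, and
define
$$
W(F)=\int\overline f(FG)\,\rho(G)\,dG+\varepsilon|F|^2 .
$$

The substitution $G\mapsto F^{-1}G$ shows that $W\in C^\infty(\M^n_+)$.
Property (a) is inherited from $\overline f$. Property (c) follows from
\eqref{eq:claim} and \eqref{eq:gain} if $\varepsilon>0$ is small.

For (b) we may assume that $\int_\Omega W(D\varphi)<\infty$. Then
$J(\cdot,\varphi)>0$ a.e., and $1/J(\cdot,\varphi)\in L_1(\Omega)$ because
$s\ge1$. By Lemma~\ref{lem:acyclic}, $A^{-1}\varphi$ is acyclic. So is
$z\mapsto(AG)^{-1}\varphi(Gz)$ for each $G\in\mathcal U$.
Lemma~\ref{lem:envelope}, applied to this mapping and the matrix $AG$, gives
$$
\int_\Omega\overline f(D\varphi\,G)\,dz\ge|\Omega|\,\overline f(AG).
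$$
Integrate against $\rho$, and use
$\int_\Omega|D\varphi|^2=|\Omega||A|^2+\int_\Omega|D\varphi-A|^2$. This
proves (b).
\end{proof}

\subsubsection{Non-attainment.}\label{ss:nonattain}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $W$ from Theorem~\ref{thm:main}. It is quasiconvex by (b). Put
$I_0=\inf_{\A_B}I$. Inserting a small copy of $\phi$ into the identity shows
that
\begin{equation}\label{eq:gap}
I_0<I(\id).
\end{equation}

Let $\varphi\in\A_B$. By Vitali's theorem we can cover $\Omega$, up to a null
set, by disjoint copies $q_i+r_i\Omega\subset\Omega$ with $r_i\le1/j$. Define
$\varphi_j(q_i+r_iz)=q_i+r_i\varphi(z)$. Then $\varphi_j\in\A_B$ and
$I(\varphi_j)=I(\varphi)$. Also $\varphi_j\to\id$ uniformly and weakly in
$W^1_p(\Omega)$. Choosing $\varphi$ with $I(\varphi)<I(\id)$, we see that $I$
is not weakly lower semicontinuous.

The same sequences show that the infimum of
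$I(\varphi)+\int_\Omega|\varphi-z|^2\,dz$ over $\A_B$ equals $I_0$. A minimizer
would satisfy both $\varphi=\id$ and $I(\varphi)=I_0$. This contradicts
\eqref{eq:gap}.
\end{proof}

\section{Examples}

In both examples $W$ is the function of Theorem~\ref{thm:main} and
$\overline\varphi=\id$.

The first example compares two classes of admissible deformations. The energy
$$
\int_\Omega\bigl(W(D\varphi)+|\varphi-z|^2\bigr)\,dz
$$
has no minimizer in $\A_B$. Restrict it to any class of homeomorphisms that
contains the identity, such as the class of \cite{MV} with a large enough
majorant $M$. By Theorem~\ref{thm:main}(b), the identity is then the unique
minimizer. By \eqref{eq:gap}, the minimum exceeds the infimum over $\A_B$ by a
positive amount that does not depend on $M$. So for quasiconvex energies a
distortion constraint can decide whether the problem has a solution at all.

The second example has no body forces. The identity is the unique minimizer of
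$I$ among Lipschitz deformations. Yet there are continuous deformations of
smaller energy arbitrarily close to it in the uniform norm. This is a
Lavrentiev gap with affine boundary data, which cannot occur for polyconvex
energies with $p\ge n$ \cite{BM}. Moreover, $W$ satisfies the growth
assumptions of \cite{CD} with $\theta(t)=t^{-s}$, and it equals its own
quasiconvex envelope. So the upper bound for the relaxed energy proved in
\cite{CD} can be strict when $p>n$.

\begin{remark}
The topological defect in Lemma~\ref{lem:bing} is three-dimensional. The six
further dimensions serve only to make it visible in the distribution of the
gradient. The construction leaves open whether this can be done for
$3\le n\le8$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKM} S.~Almi, S.~Kr\"omer, A.~Molchanova,
A new example for the Lavrentiev phenomenon in nonlinear elasticity,
arXiv:2309.08288.

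\bibitem{AFGKK} K.~Astala, D.~Faraco, A.~Guerra, A.~Koski, J.~Kristensen,
Lower semicontinuity, Stoilow factorization and principal maps,
arXiv:2401.16138.

\bibitem{Ball77} J.~M.~Ball,
Convexity conditions and existence theorems in nonlinear elasticity,
Arch. Rational Mech. Anal. 63 (1977), 337--403.

\bibitem{Ball81} J.~M.~Ball,
Global invertibility of Sobolev functions and the interpenetration of matter,
Proc. Roy. Soc. Edinburgh Sect. A 88 (1981), 315--328.

\bibitem{Ball02} J.~M.~Ball,
Some open problems in elasticity, in: Geometry, Mechanics, and Dynamics,
Springer, New York, 2002, 3--59.

\bibitem{BM} J.~M.~Ball, F.~Murat,
$W^{1,p}$-quasiconvexity and variational problems for multiple integrals,
J. Funct. Anal. 58 (1984), 225--253.

\bibitem{BHMR} M.~Barchiesi, D.~Henao, C.~Mora-Corral, R.~Rodiac,
A Lavrentiev phenomenon in the neo-Hookean model, arXiv:2603.22873.

\bibitem{BKa} B.~Bene\v{s}ov\'a, M.~Kampschulte,
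Gradient Young measures generated by quasiconformal maps in the plane,
arXiv:1409.1552.

\bibitem{BK} B.~Bene\v{s}ov\'a, M.~Kru\v{z}\'ik,
Characterization of gradient Young measures generated by homeomorphisms in the
plane, arXiv:1308.3377.

\bibitem{Bing} R.~H.~Bing,
Decompositions of $E^3$, in: Topology of 3-Manifolds and Related Topics,
Prentice-Hall, 1962, 5--21.

\bibitem{CD} S.~Conti, G.~Dolzmann,
On the theory of relaxation in nonlinear elasticity with constraints on the
determinant, arXiv:1403.5779.

\bibitem{FHM} M.~Foss, W.~J.~Hrusa, V.~J.~Mizel,
The Lavrentiev gap phenomenon in nonlinear elasticity,
Arch. Ration. Mech. Anal. 167 (2003), 337--365.

\bibitem{Gr} Y.~Grabovsky,
From microstructure-independent formulas for composite materials to rank-one
convex, non-quasiconvex functions,
Arch. Ration. Mech. Anal. 227 (2018), 607--636.

\bibitem{KO} I.~Kangasniemi, J.~Onninen,
Fibers of monotone maps of finite distortion, arXiv:2201.03995.

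\bibitem{KRW} K.~Koumatos, F.~Rindler, E.~Wiedemann,
Orientation-preserving Young measures, arXiv:1307.1007.

\bibitem{MV} A.~O.~Molchanova, S.~K.~Vodop$'$yanov,
Variational problems of nonlinear elasticity in certain classes of mappings
with finite distortion, arXiv preprint, 2015.

\bibitem{Mor} C.~B.~Morrey,
Quasi-convexity and the lower semicontinuity of multiple integrals,
Pacific J. Math. 2 (1952), 25--53.

\bibitem{Mul} S.~M\"uller,
Variational models for microstructure and phase transitions,
Lecture Notes in Math. 1713, Springer, 1999, 85--210.

\bibitem{Pal} R.~S.~Palais,
Extending diffeomorphisms, Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem{Resh} Yu.~G.~Reshetnyak,
On the stability of conformal mappings in multidimensional spaces,
Siberian Math. J. 8 (1967), 69--85.

\bibitem{Sv} V.~\v{S}ver\'ak,
Rank-one convexity does not imply quasiconvexity,
Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

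\end{thebibliography}

\end{document}
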